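\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\T{{\mathcal T}}
\newcommand\That{\widehat{\mathcal T}}
\newcommand\QQ{{\mathcal Q}}
\newcommand\GG{{\mathcal G}}
\newcommand\DD{{\mathcal D}}
\newcommand\Hyp{{\mathbb H}}
\newcommand\Mod{\operatorname{Mod}}
\newcommand\CT{\operatorname{CT}}
\newcommand\tr{\operatorname{tr}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}

\title{Bers compactifications determine their basepoints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in complex dimension at least two, the natural map between two distinct Bers slices never extends continuously to their closures, and that the mapping class group acts continuously only at the quasiconformally rigid points of a Bers boundary. We also show that the deformation space of an acylindrical 3-manifold with connected boundary, viewed as a compactification of Teichm\"uller space, determines the skinning map.
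\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a connected oriented surface of finite type, and let $d$ be the complex dimension of its Teichm\"uller space $\T(S)$. Each $X\in\T(\bar S)$ gives a compactification of $\T(S)$, namely the closure of the Bers slice
$$B_X=\{Q(X,Y)\ |\ Y\in\T(S)\}$$
in the space $AH(S)$ of Kleinian surface groups. Here $Q(X,Y)$ is the quasifuchsian group with conformal boundary $X$ on the bottom and $Y$ on the top. Kerckhoff and Thurston \cite{KT} discovered that the change of basepoint
$$\Phi_{X,X'}:B_X\to B_{X'},\qquad Q(X,Y)\mapsto Q(X',Y),$$
need not extend to the closures. Their examples led to the expectation, recorded by Bromberg \cite[Sec.~1]{bromberg}, that for $d\ge2$ it never extends to a homeomorphism.

Our main result confirms this in a local form. We say that a map $\Phi$ between slices {\em has a limit} at a boundary point $\rho$ if $\Phi(\rho_n)$ converges whenever $\rho_n\to\rho$.

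\begin{theorem}\label{main}
If $d\ge2$ and $X\ne X'$, then the points at which $\Phi_{X,X'}$ has no limit are dense in $\partial B_X$.
\end{theorem}

The mapping class group $\Mod(S)$ acts on $B_X$ through its action on $\T(S)$.

\begin{corollary}\label{mcg}
If $d\ge2$, then $\psi\in\Mod(S)$ extends continuously to $\overline{B}_X$ if and only if $\psi X=X$.
\end{corollary}

A point of $\partial B_X$ is {\em quasiconformally rigid} if its top conformal boundary is a possibly empty union of thrice-punctured spheres. Bers \cite{bers-action} showed that mapping classes have limits at such points. When $d=1$ all boundary points are rigid and every change of basepoint extends, so the hypothesis $d\ge2$ is necessary. We prove the converse of Bers' theorem.

\begin{theorem}\label{rigid}
If $d\ge2$ and $\rho\in\partial B_X$, then the following are equivalent:
\begin{enumerate}
\item $\rho$ is quasiconformally rigid;
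\item $\Phi_{X,X'}$ has a limit at $\rho$ for every $X'$;
\item every mapping class has a limit at $\rho$.
\end{enumerate}
If $\rho$ is not rigid, then the $X'$ for which $\Phi_{X,X'}$ has a limit at $\rho$ lie in a proper analytic subset of $\T(\bar S)$.
\end{theorem}

Nor can the action be repaired by passing to a non-trivial Hausdorff quotient of the boundary.

\begin{corollary}\label{quotient}
Suppose that $d\ge2$ and that $K$ is a Hausdorff compactification of $\T(S)$ to which the action of $\Mod(S)$ extends continuously. If the identity of $\T(S)$ extends to a continuous map $\overline B_X\to K$, then $K$ is the one-point compactification.
\end{corollary}

An acylindrical hyperbolizable 3-manifold $M$ with boundary $S$ also compactifies $\T(S)$, as a component of the deformation space $AH(M)$. We use the word {\em slice} for both kinds of embedding of $\T(S)$, and regard $B_X$ as a slice whose skinning map is the constant $X$. Precise definitions are in Section \ref{background}. Theorem \ref{main} is a special case of the following classification.

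\begin{theorem}\label{slices}
Suppose that $d\ge2$ and that $B$ and $B'$ are slices over $S$ with skinning maps $\sigma$ and $\sigma'$. If $\sigma=\sigma'$, then the natural map $\Phi:B\to B'$ extends to a homeomorphism of the closures. If $\sigma\neq\sigma'$, then the points at which $\Phi$ has no limit are dense in $\partial B$.
\end{theorem}

\begin{corollary}\label{acyl}
The compactification of $\T(S)$ given by an acylindrical manifold is never a Bers compactification. The mapping classes which extend continuously to it are those which commute with the skinning map, and they form a finite group.
\end{corollary}

These statements concern the natural maps. We do not decide whether the closures are homeomorphic as abstract spaces.

\subsection*{History and prior results}

Bers constructed his boundary in \cite{bers-slice} and studied the action of the mapping class group on it in \cite{bers-action}. Abikoff \cite{abikoff} related its geometrically finite points to noded Riemann surfaces. By analyzing geometric limits of iterated Dehn twists, Kerckhoff and Thurston \cite{KT} showed that in genus two there are slices between which the change of basepoint does not extend, and a slice to whose closure the action does not extend. Brock \cite{brock-iteration} described the limits obtained by iterating an arbitrary mapping class. Zhang \cite{zhang} proved a related non-extension theorem for the Bers isomorphism of the Bers fiber space. As far as we know, the earlier results on change of basepoint give the existence of bad pairs $(X,X')$ and do not treat an arbitrary pair.

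In the positive direction, Ito \cite{ito} gave a sufficient condition for continuity of the action on a larger space of function groups. Ohshika \cite{ohshika-reduced} proved Thurston's conjecture that the dependence on $X$ disappears once each quasiconformal deformation space in $\partial B_X$ is collapsed to a point. His quotient is not Hausdorff, and Corollary \ref{quotient} shows that this cannot be avoided.

Our convergence criterion adapts an argument of Brock, Bromberg, Canary, Lecuire and Minsky \cite{BBCLM}, which builds on \cite{BBCM}. They describe the neighborhoods of a quasiconformally rigid point by lengths and subsurface projections, and they isolate the skinning map as the way in which the rest of the manifold affects these neighborhoods. A bound on this effect gives local connectivity at the rigid point. We work at nearby boundary points with one modulus, and find that the compactification determines the skinning map.

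\subsection*{Sketch of proof}

Let $\GG\subset\overline B\times\overline{B'}$ be the closure of the graph of $\Phi$. We must find points of $\partial B$ over which $\GG$ has more than one point.

\subsubsection*{Convergence from end invariants}
The argument of \cite[Prop.~3.1]{BBCLM} combines compactness, recognition of the end invariants of a limit, and the Ending Lamination Theorem. Away from rigid points it still gives a sufficient condition for convergence, and this condition is the same in every slice (Proposition \ref{converge}). Hence $\GG$ contains all pairs with equal end invariants. The criterion also lets us replace degenerate ends by thrice-punctured spheres.

\subsubsection*{Dehn twist orbits}
Let $\alpha$ be a node of the conformal boundary of $\rho\in\partial B$. The projective structure at infinity gives preferred coordinates $u$ and $v$ on the two sides of the node. Open the node by the rule $uv=t$ and twist repeatedly about $\alpha$. As in \cite{KT}, the resulting groups converge to $\rho$. If $\Phi$ has a limit at $\rho$, it follows that the two slices open the node along the same holomorphic curve (Proposition \ref{drift}).

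\subsubsection*{Recovering the projective structure}
We compare the two curves by expanding in $t$ (Proposition \ref{jets}). The first order term is due to Wolpert \cite{wolpert}. It vanishes when one side of the node is a thrice-punctured sphere, which is the typical case next to a maximal cusp. We then go to order two or four, where the leading terms are multiples of two non-zero Fourier coefficients of modular forms. As a result, if $\Phi$ extends near a maximal cusp, then the two slices give the same representation of $\pi_1(S)$ at that cusp. Density of maximal cusps completes the proof.

\section{Background}\label{background}

From now on $d\ge2$.

\subsection{Slices and skinning maps}

A {\em slice over $S$} is a holomorphic family $B=\{\rho_Y\}_{Y\in\T(S)}$ in the space $AH(M)$ of conjugacy classes of discrete faithful representations $\pi_1(M)\to{\rm PSL}(2,\mathbb C)$, of one of the following two kinds.
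\begin{enumerate}[(i)]
\item $M=S\times[0,1]$ and $\rho_Y=Q(X,Y)$ for a fixed $X$. We identify $S$ with $S\times\{1\}$, and loops about punctures are required to be parabolic.
\item $S$ is closed, $M$ is a compact, oriented, hyperbolizable, acylindrical 3-manifold with incompressible boundary $\partial M=S$, and $\rho_Y$ is the convex cocompact structure on $M$ with conformal boundary $Y$.
\end{enumerate}
The closure $\overline B$ is compact \cite{bers-slice,thurston}. We write $\partial B=\overline B\setminus B$ and $\rho^S=\rho|_{\pi_1(S)}$. The {\em skinning map} $\sigma:\T(S)\to\T(\bar S)$ is defined by $\rho_Y^S=Q(\sigma(Y),Y)$. Objects belonging to a second slice carry primes, and the natural map is $\Phi(\rho_Y)=\rho'_Y$.

In both cases $B$ is a relatively compact open subset of a complex manifold $\mathcal X$ on which squared traces are holomorphic. In case (i) this is the Bers embedding. In case (ii), $\mathcal X$ is a neighborhood of $AH(M)$ in the character variety, see \cite{kapovich}.

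\subsection{Ending invariants and limits}

An {\em end invariant} $\nu$ on $S$ consists of a multicurve $p_\nu$ and, on each component of $S\setminus p_\nu$, either a conformal structure of finite type or an ending lamination. We call the component {\em conformal} or {\em degenerate} accordingly. The lamination $\lambda_W$ on a degenerate component $W$ is a point in the boundary of the curve complex $\mathcal C(W)$. The end invariants without laminations form the augmented Teichm\"uller space $\That(S)$, and for them the curves of $p_\nu$ are called {\em nodes}.

Each $\rho\in\overline B$ has an end invariant $\nu(\rho)$ on $S$, which is also the top end invariant of $\rho^S$ (see \cite{BBCM} and \cite[Secs.~2, 4]{BBCLM}). In case (i) the bottom invariant is always $X$. The map $\rho\mapsto\nu(\rho)$ is injective on $\overline B$ by the Ending Lamination Theorem \cite{ELC}, and every end invariant occurs \cite{ohshika-ending}. We write $\nu\mapsto\rho_\nu$ for the inverse. Changing the conformal structures in $\nu$ deforms $\rho_\nu$ quasiconformally. If $P$ is a pants decomposition, then $\rho_P$ is called a {\em maximal cusp}.

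\begin{theorem}[McMullen \cite{mcmullen}; Canary--Culler--Hersonsky--Shalen \cite{CCHS}]\label{dense}
Maximal cusps are dense in the boundary of every Bers slice of positive dimension, and in the boundary of every slice of kind (ii).
\end{theorem}

In the next statement $\pi_W$ denotes subsurface projection to $\mathcal C(W)$.

\begin{theorem}[\cite{pull-out}; see also {\cite[Sec.~2.5]{ohshika-reduced}}]\label{endlam}
Suppose that $\eta_n\to\eta$ in $AH(S)$, and let $\nu_n$ be the top end invariant of $\eta_n$. If $W$ is an essential subsurface other than an annulus or a pair of pants, and $\pi_W(\nu_n)\to\lambda\in\partial\mathcal C(W)$, then $\lambda$ is a top ending lamination of $\eta$.
\end{theorem}

We also need hyperbolic Dehn filling in infinite volume. It goes back to Bonahon and Otal \cite{bonahon-otal}. The following form, which allows rank one cusps, is contained in \cite[Sec.~2.5]{bromberg}.

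\begin{theorem}\label{filling}
Let $\widehat N$ be a geometrically finite hyperbolic 3-manifold, and let $\{\beta_n\}$ be distinct slopes on one of its rank two cusps. For large $n$, the filling of $\widehat N$ along $\beta_n$ has a geometrically finite structure with the same conformal boundary as $\widehat N$. The induced representations of $\pi_1(\widehat N)$ converge to the holonomy of $\widehat N$.
\end{theorem}

\subsection{Projective structures at infinity}\label{projective}

For a Riemann surface $F$ of finite type, let $\QQ(F)$ be the space of holomorphic quadratic differentials with at most simple poles at the punctures. This is the cotangent space to $\T(F)$. It is zero for a thrice-punctured sphere. For a once-punctured torus it is spanned by a differential with neither a zero nor a pole at the puncture. For every other connected hyperbolic $F$, Riemann--Roch gives an element with a pole at any prescribed puncture. On a four-punctured sphere every non-zero element has poles at all four punctures.

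Each conformal component $F$ of $\nu$ inherits a projective structure from $\rho_\nu$. Its developing map is injective and its holonomy is $\rho_\nu|_{\pi_1(F)}$. If the holonomy about a puncture is normalized to be $z\mapsto z+1$, then one of the functions $e^{\pm2\pi iz}$ is a local coordinate $u$ vanishing at the puncture. We call it a {\em cusp coordinate}. It is unique up to a constant factor, and it is univalent on any embedded horodisk neighborhood of the puncture.

Let $u'$ be the cusp coordinate coming from $\rho'_\nu$, scaled so that
$$u'=u\,e^{a(u)},\qquad a(u)=a_1u+a_2u^2+\cdots.$$
The two projective structures differ by a holomorphic quadratic differential $\varphi$. Computing the Schwarzian derivative of $\log u'$ with respect to $\log u$ gives
\begin{equation}\label{schwarzian}
\varphi=\Big(a_1u+\big(8a_2-\tfrac52a_1^2\big)u^2+\cdots\Big)\Big(\frac{du}{u}\Big)^2 .
\end{equation}
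In particular $\varphi\in\QQ(F)$. If $\varphi=0$, then $\rho_\nu$ and $\rho'_\nu$ are conjugate on $\pi_1(F)$.

For the same reason, the projective structure on a thrice-punctured sphere is always the Fuchsian structure $\Hyp^2/\Gamma(2)$. We call $v=e^{\pi i\tau}$, $\tau\in\Hyp^2$, its {\em standard coordinate}.

\subsection{Opening a node}\label{plumbing}

Let $\Sigma$ be a hyperbolic Riemann surface of finite type with two distinguished punctures $p^+\neq p^-$, such that each component of $\Sigma$ has at least one of them. Joining $p^+$ to $p^-$ gives a noded surface, obtained by pinching a curve $\alpha$ in a connected surface $V$. If $D_\alpha$ is the Dehn twist about $\alpha$, then
$$\DD=\big(\T(V)\cup\T(\Sigma)\big)/\langle D_\alpha\rangle$$
is a complex manifold in which $\T(\Sigma)$ is a smooth hypersurface. Given coordinates $u$ at $p^+$ and $v$ at $p^-$, and a small $t$, let $\Sigma_t(u,v)\in\DD$ be obtained by removing small disks about $p^\pm$ and gluing by $uv=t$. The glued annulus is the {\em neck}.

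We use the following standard facts, see Masur \cite{masur}, Hubbard--Koch \cite{HK} and Wolpert \cite{wolpert}.

\begin{enumerate}[(P1)]
\item $\Sigma_t(u,v)$ depends continuously on all the data, and holomorphically on $t$ and on any holomorphic parameters for $(\Sigma,u,v)$. If coordinates $(u_\zeta,v_\zeta)$ are chosen holomorphically for $\zeta\in\T(\Sigma)$, then $(\zeta,t)\mapsto\zeta_t(u_\zeta,v_\zeta)$ is locally biholomorphic along $t=0$.

\item Let $G$ be a holomorphic function near $\Sigma$ in $\DD$. Along a plumbing family with parameters $(s,t)$, the covector $dG$ is represented by quadratic differentials with at most simple poles at the remaining punctures. On the neck they have the form $f(u,v,s)(du/u)^2$, where $f$ is holomorphic near $u=v=0$. At $t=0$ one obtains the element of $\QQ(\Sigma)$ which represents $d(G|_{\T(\Sigma)})$.

\item For $t\ne0$, if the gluing is changed infinitesimally by a holomorphic vector field $h\,u\partial_u$ on the neck, then the derivative of $G$ is $\CT(hf)$, the constant term of the Laurent series of $hf$ on the neck.
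\end{enumerate}
Fact (P3) is Serre duality. We have scaled the pairing to remove a universal constant.

\section{A convergence criterion common to all slices}

In this section we adapt the proof of \cite[Prop.~3.1]{BBCLM} to boundary points which need not be rigid. For related convergence theorems, see Abikoff \cite{abikoff} and Anderson--Lecuire \cite{AL}.

\begin{proposition}\label{converge}
Let $\nu$ be an end invariant, and suppose that $Z_n\in\That(S)$ satisfy the following conditions.
\begin{enumerate}[(a)]
\item No node of $Z_n$ crosses $p_\nu$, and the length of $p_\nu$ in $Z_n$ tends to zero.
\item Each conformal component $F$ of $\nu$ lies in a component of $Z_n$, and the resulting Fuchsian representations of $\pi_1(F)$ converge to the one given by $\nu$.
\item Each degenerate component $W$ of $\nu$ contains a non-peripheral node of $Z_n$, and these nodes converge to $\lambda_W$.
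\end{enumerate}
Then $\rho_{Z_n}\to\rho_\nu$ in every slice. Moreover, the developing maps of the projective structures on each conformal component converge.
\end{proposition}

\begin{proof}
We may assume that $\nu\notin\T(S)$. By compactness we may suppose that $\rho_n=\rho_{Z_n}$ converges, as a sequence of representations, to some $\eta\in\overline B$. It suffices to show that $\nu(\eta)=\nu$. By (c) and Theorem \ref{endlam}, each $\lambda_W$ is part of $\nu(\eta)$.

Let $F$ be a conformal component, and let $j_n\to j$ be the Fuchsian representations in (b). Uniformizing the component of $Z_n$ which contains $F$ gives a conformal map $f_n$ from $\Hyp^2$ onto a component $\Omega_n$ of the domain of discontinuity of $\rho_n$. It conjugates $j_n$ to $\rho_n|_{\pi_1(F)}$. There are M\"obius maps $m_n$ such that a subsequence of $m_nf_n$ converges to a univalent map. Then both $\rho_n$ and $m_n\rho_nm_n^{-1}$ converge on $\pi_1(F)$. Since $\eta(\pi_1(F))$ is non-elementary, $\{m_n\}$ is bounded. So a subsequence of $\{f_n\}$ converges to a univalent map $f$ which conjugates $j$ to $\eta|_{\pi_1(F)}$.

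Suppose that $\eta(\gamma)f(x)=f(y)$ for some $\gamma\in\pi_1(M)$. By Hurwitz's theorem, $\rho_n(\gamma)f_n(x)=f_n(y_n)$ for large $n$, with $y_n\to y$. Thus $\rho_n(\gamma)$ preserves $\Omega_n$, and $\gamma$ is represented in $Z_n$ by a loop of bounded length based at the image of $x$. Since $\{j_n\}$ converges, this basepoint stays a bounded distance from the thick part of $F$. By (a) and the collar lemma the loop eventually lies in $F$, so $\gamma\in\pi_1(F)$.

It follows that $f$ embeds $\Hyp^2/j(\pi_1(F))$ conformally in a component of the conformal boundary of $\eta$. Both surfaces have finite type, and loops about the punctures of the first have non-trivial holonomy. So the embedding is onto. As $F\neq S$, this component is not the bottom component in case (i). It therefore corresponds to a subsurface of $S$ whose fundamental group is conjugate to $\pi_1(F)$ in $\pi_1(M)$. The conjugating element lies in $\pi_1(S)$, by acylindricity in case (ii). Hence $F$ is a conformal component of $\nu(\eta)$, with the marked structure prescribed by $\nu$.

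Therefore $\nu(\eta)=\nu$, and $f$ is the developing map of $\rho_\nu$ on $F$.
\end{proof}

The hypotheses hold when $Z_n\to\nu$ in $\That(S)$. Moreover, every end invariant is approached by some sequence as in the proposition. So if $\GG\subset\overline B\times\overline{B'}$ is the closure of the graph of $\Phi$, then
\begin{equation}\label{diagonal}
(\rho_\nu,\rho'_\nu)\in\GG\qquad\text{for every end invariant }\nu.
\end{equation}
By compactness, $\Phi$ has a limit at $\rho_\nu$ if and only if this is the only point of $\GG$ over $\rho_\nu$.

\section{Limits of Dehn twist orbits}\label{twists}

In this section we construct further points of $\GG$ over $\rho_\nu$.

Fix two slices, an end invariant $\nu$, and a curve $\alpha\in p_\nu$ with a conformal component on at least one side. Let $\Sigma$ be the union of the components of $\nu$ adjacent to $\alpha$, where a degenerate component is replaced by a thrice-punctured sphere. Let $p^\pm$ be the punctures corresponding to $\alpha$, and let $(u,v)$ be cusp coordinates for $\rho_\nu$ there. On a thrice-punctured sphere we always use the standard coordinate.

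For $\zeta\in\T(\Sigma)$ near $\Sigma$, let $\nu(\zeta)$ be obtained from $\nu$ by giving the conformal components adjacent to $\alpha$ the structure $\zeta$. Let $(u'_\zeta,v'_\zeta)$ be the cusp coordinates for $\rho'_{\nu(\zeta)}$. We parameterize $\zeta$ by a holomorphic family of Beltrami differentials which vanish on fixed horodisks about $p^\pm$, and we scale $u'_\zeta$ and $v'_\zeta$ to have the same derivatives at $p^\pm$ as $u$ and $v$. They are then univalent functions on these fixed disks, and they depend holomorphically on $\zeta$ by the Ahlfors--Bers theorem. By (P1),
$$\Psi(\zeta,t')=\zeta_{t'}(u'_\zeta,v'_\zeta)$$
is biholomorphic near $(\Sigma,0)$. So for small $t$ we may write
\begin{equation}\label{defdrift}
\Sigma_t(u,v)=\Psi\big(\zeta(t),t'(t)\big).
\end{equation}
We call the holomorphic germ $t\mapsto\zeta(t)$ the {\em drift} at $(\nu,\alpha)$. Note that $\zeta(0)=\Sigma$.

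\begin{proposition}\label{drift}
For all small $t$, we have $(\rho_\nu,\rho'_{\nu(\zeta(t))})\in\GG$. In particular, if $\Phi$ has a limit at $\rho_\nu$, then the drift is constant.
\end{proposition}

We first identify the limit of a Dehn twist orbit. The geometric picture is that of Kerckhoff--Thurston \cite{KT} and Bromberg \cite[Sec.~3]{bromberg}. The relation between adjoining a parabolic and plumbing goes back to Earle and Marden, see \cite{marden}, and to Kra \cite{kra}. We include the proof because we need a uniform range for $t$.

\begin{lemma}\label{twist}
Let $\alpha$ be a node of $Z\in\That(S)$, and let $\Sigma$ be the union of the components adjacent to it. Suppose that cusp coordinates $u$ and $v$ for $\rho_Z$ map neighborhoods of $p^\pm$ conformally onto the disk of radius $r$, and that $0<|t|<e^{-4\pi}r^2$. Let $Y\in\That(S)$ be obtained from $Z$ by replacing $\Sigma$ with a marked surface representing $\Sigma_t(u,v)$. Then $\rho_{D_\alpha^kY}\to\rho_Z$ as $|k|\to\infty$.
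\end{lemma}

\begin{proof}
Let $\Gamma$ be the image of $\rho_Z$, normalized so that $\alpha$ acts by $A(z)=z+1$. The stabilizer of $\infty$ is $\langle A\rangle$. The two punctures lie on opposite sides of the cusp, so we may write $u=c^+e^{2\pi iz}$ and $v=c^-e^{-2\pi iz}$. The sets $\{|u|<r\}$ and $\{|v|<r\}$ lift to half-planes $\{\Im z>h^+\}$ and $\{\Im z<h^-\}$, which miss the limit set. Put
$$H^+=\{\Im z>h^++1\},\qquad H^-=\{\Im z<h^--1\}.$$
If $\gamma\in\Gamma\setminus\langle A\rangle$, then Shimizu's lemma gives
$$|\gamma(z)-\gamma(\infty)|\le|z-\gamma^{-1}(\infty)|^{-1}.$$
Both $\gamma(\infty)$ and $\gamma^{-1}(\infty)$ lie in the strip $\{h^-\le\Im z\le h^+\}$. So $\gamma$ moves $H^+\cup H^-$ off itself.

Choose $w$ with $c^+c^-e^{2\pi iw}=t$. The bound on $|t|$ says that $\Im w>h^+-h^-+2$. Thus $T(z)=z+w$ carries a horizontal line in $H^-$ to a horizontal line in $H^+$. By Maskit's second combination theorem \cite{maskit}, $\widehat\Gamma=\langle\Gamma,T\rangle$ is discrete and geometrically finite. Its quotient $\widehat N$ is obtained from $\Hyp^3/\Gamma$ by removing the images of the half-spaces beyond these two lines and gluing by $T$. On the conformal boundary this gluing is $uv=t$. So the conformal boundary of $\widehat N$ is $Y$, together with $X$ in case (i).

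Topologically, $\widehat N$ is the interior of $M$ minus a copy of $\alpha$ lying in a collar of $S$. The subgroup $\Gamma$ is carried by the part of $M$ outside the collar. Each slope $TA^k$ meets the longitude $A$ once, so filling along it gives $M$ again, with fundamental group identified with $\Gamma$. Increasing $k$ by one changes the marking of $S$ by one Dehn twist about $\alpha$. Hence, up to a shift and a sign in $k$, the filled representations restrict on $\Gamma$ to $\rho_{D_\alpha^kY}$. They converge to $\rho_Z$ by Theorem \ref{filling}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{drift}]
For each degenerate component $W$ of $\nu$, choose pants decompositions $P_n^W$ of $W$ containing curves which converge to $\lambda_W$. Let $Z_n(\zeta)\in\That(S)$ be obtained from $\nu(\zeta)$ by replacing each $\lambda_W$ with nodes along $P_n^W$. If there are no degenerate components, then $Z_n(\zeta)=\nu(\zeta)$. The components of $Z_n(\zeta)$ adjacent to $\alpha$ form a copy of $\zeta$, which we identify with $\zeta$.

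Let $(u_n,v_n)$ be the cusp coordinates for $\rho_{Z_n(\Sigma)}$, and let $(u'_{n,\zeta},v'_{n,\zeta})$ be those for $\rho'_{Z_n(\zeta)}$, all scaled as above. They are normalized univalent functions on fixed disks, holomorphic in $\zeta$. By Koebe's theorems they form a normal family, and their images contain a disk of fixed radius $r$. By the last assertion of Proposition \ref{converge}, they converge to $(u,v)$ and $(u'_\zeta,v'_\zeta)$. So the maps
$$\Psi_n(\zeta,t')=\zeta_{t'}(u'_{n,\zeta},v'_{n,\zeta})$$
converge to $\Psi$ uniformly near $(\Sigma,0)$.

Fix $t\ne0$ so small that $(\zeta(t),t'(t))$ lies in this neighborhood and $|t|,|t'(t)|<e^{-4\pi}r^2$. Note that $t'(t)\neq0$. Since $\Psi$ is biholomorphic and $\Sigma_t(u_n,v_n)\to\Sigma_t(u,v)$, for large $n$ we can solve
$$\Sigma_t(u_n,v_n)=\Psi_n(\zeta_n,t'_n)\qquad\text{with }(\zeta_n,t'_n)\to(\zeta(t),t'(t)).$$
Let $Y_n$ be obtained from $Z_n(\Sigma)$ by replacing $\Sigma$ with a marked surface representing this point of $\DD$. We apply Lemma \ref{twist} to $Y_n$ in each of the two slices, and obtain
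$$\big(\rho_{D_\alpha^kY_n},\rho'_{D_\alpha^kY_n}\big)\to\big(\rho_{Z_n(\Sigma)},\rho'_{Z_n(\zeta_n)}\big)\qquad\text{as }k\to\infty.$$
By \eqref{diagonal} the limit lies in $\GG$. Letting $n\to\infty$ and using Proposition \ref{converge}, we get $(\rho_\nu,\rho'_{\nu(\zeta(t))})\in\GG$.

If $\Phi$ has a limit at $\rho_\nu$, then $\rho'_{\nu(\zeta(t))}=\rho'_\nu$, so $\zeta(t)=\Sigma$.
\end{proof}

\section{Obstructions to constant drift}

We keep the notation of Section \ref{twists}. Let $\varphi\in\QQ(\Sigma)$ be the difference between the projective structures of $\rho'_\nu$ and $\rho_\nu$. For $q\in\QQ(\Sigma)$ we write the expansions at $p^+$ and $p^-$ as
$$q=\sum_{j\ge1}q_j^+u^j\Big(\frac{du}u\Big)^2,\qquad q=\sum_{j\ge1}q_j^-v^j\Big(\frac{dv}v\Big)^2.$$

\begin{proposition}\label{jets}
Suppose that the drift at $(\nu,\alpha)$ is constant.
\begin{enumerate}
\item For every $q\in\QQ(\Sigma)$, we have $\varphi_1^+q_1^-+\varphi_1^-q_1^+=0$.
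\item Suppose that $p^-$ lies on a thrice-punctured sphere and that $p^+$ lies on a component $F$ of another type. Then $\varphi_1^+=0$. If $F$ is a once-punctured torus, then also $\varphi_2^+=0$.
\item If $p^+$ lies on a once-punctured torus, then $\varphi_2^-=\frac32(\varphi_1^-)^2$.
\end{enumerate}
\end{proposition}

Part (1) also follows from Wolpert's formula \cite{wolpert} for the initial tangent of a plumbing. Parts (2) and (3) require terms of higher order in $t$.

Assume for the rest of the section that the drift is constant. Write the cusp coordinates of $\rho'_\nu$ as $u'=ue^{a(u)}$ and $v'=ve^{b(v)}$, where $a=\sum_{j\ge1}a_ju^j$ and $b=\sum_{j\ge1}b_jv^j$. For $s\in[0,1]$, put
$$u_s=ue^{sa},\qquad v_s=ve^{sb}.$$
We expand $a=\sum a_j(s)u_s^j$ and $b=\sum b_j(s)v_s^j$. Then
\begin{equation}\label{ajs}
a_1(s)=a_1,\qquad a_2(s)=a_2-sa_1^2,
\end{equation}
and likewise for $b$.

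Given $q\in\QQ(\Sigma)$, choose a holomorphic function $G_0$ near $\Sigma$ in $\T(\Sigma)$ with value $0$ and differential $q$ at $\Sigma$. Define $G$ near $\Sigma$ in $\DD$ by $G(\Psi(\zeta,t'))=G_0(\zeta)$, and let
$$g(s,t)=G\big(\Sigma_t(u_s,v_s)\big).$$
We have $g(1,t)=0$ by construction, and $g(0,t)=0$ by \eqref{defdrift}, since the drift is constant. Hence
\begin{equation}\label{integral}
\int_0^1\partial_sg(s,t)\,ds=0.
\end{equation}

On the neck of $\Sigma_t(u_s,v_s)$, write $dG=f\,(du_s/u_s)^2$ with Laurent expansion
$$f=f_0+\sum_{j\ge1}f_j^+u_s^j+\sum_{j\ge1}f_j^-v_s^j,\qquad u_sv_s=t.$$
By (P2) the coefficients are holomorphic in $t$, including at $t=0$, where they are the coefficients of $q$ in the coordinates $u_s$ and $v_s$. So $f_1^\pm=q_1^\pm+O(t)$, and $f_2^+=q_2^++O(t)$ whenever $q_1^+=0$. Cauchy's estimates bound $a_j(s)$, $b_j(s)$ and $f_j^\pm$ by $C^j$ for a constant $C$. This justifies the termwise estimates below, all of which are uniform in $s$.

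\begin{lemma}\label{variation}
We have
$$t\,\partial_tg=f_0,\qquad-\partial_sg=\sum_{j\ge1}t^j\big(a_j(s)f_j^-+b_j(s)f_j^+\big).$$
In particular, if $\partial_sg=O(t^m)$, then $f_0=O(t^m)$.
\end{lemma}

\begin{proof}
The gluing is given by $\log u+\log v+s(a+b)=\log t$. Varying $\log t$ changes it by the vector field $u_s\partial_{u_s}$. Varying $s$ changes it by $-(a+b)u_s\partial_{u_s}$. By (P3), $t\,\partial_tg=\CT(f)$ and $-\partial_sg=\CT((a+b)f)$. These are the stated formulas, because $u_s^jv_s^j=t^j$. Finally, since $g(0,t)=0$, the estimate $\partial_sg=O(t^m)$ gives $g=O(t^m)$, and so $t\,\partial_tg=O(t^m)$.
\end{proof}

A thrice-punctured sphere has no moduli, so on it $dG$ is determined by its polar part.

\begin{lemma}\label{pants}
Suppose that $p^-$ lies on a thrice-punctured sphere $R$ which does not contain $p^+$. Then $b=0$, each $f_j^-$ vanishes at $t=0$, and
\begin{align*}
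f_1^-&=4tf_1^++O(t^3),\\
f_2^-&=132\,t^2f_2^+-16f_0+O(t^4),\\
f_3^-&=O\big(|tf_1^+|+|t|^3\big).
\end{align*}
\end{lemma}

\begin{proof}
The first two assertions hold because $v=v'$ is standard and $\QQ(R)=0$. The modular function for $\Gamma(2)$ has the classical expansion
$$\lambda=16v\,(1-8v+44v^2-192v^3+718v^4-\cdots).$$
Thus
$$x=\frac{16}\lambda-8=v^{-1}+20v-62v^3+\cdots$$
identifies $R$ with $\mathbb C\setminus\{\pm8\}$, with $p^-$ at infinity. It is an odd function of $v$, because $\lambda(\tau+1)=\lambda(\tau)/(\lambda(\tau)-1)$. For $k\ge1$, define $e_k$ by
$$x^{k-1}(64-x^2)\,\partial_x=e_k(v)\,v\partial_v.$$
Then $e_k=x^{k-1}e_1$ has the parity of $k$, and
\begin{align*}
e_1&=\frac{x^2-64}{-v\,dx/dv}=\frac{v^{-2}-24+276v^2+\cdots}{v^{-1}-20v+186v^3+\cdots}=v^{-1}-4v+10v^3+\cdots,\\
e_2&=v^{-2}+16-132v^2+\cdots,\\
e_3&=v^{-3}+36v^{-1}+O(v).
\end{align*}
These vector fields are holomorphic in $x\in\mathbb C$ and vanish at $\pm8$, where $dG$ has at most simple poles. So their contractions with $dG$ are holomorphic 1-forms on the disk in the $x$-plane bounded by a circle in the neck. By Cauchy's theorem, $\CT(e_kf)=0$. Substituting
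$$f=f_0+\sum_{j\ge1}t^jf_j^+v^{-j}+\sum_{j\ge1}f_j^-v^j$$
and taking $k=1,2,3$ gives the three estimates in turn.
\end{proof}

\begin{proof}[Proof of Proposition \ref{jets}]
By \eqref{schwarzian}, $\varphi_1^+=a_1$ and $\varphi_1^-=b_1$.

(1) Lemma \ref{variation} gives $-\partial_sg=(a_1q_1^-+b_1q_1^+)t+O(t^2)$. Now apply \eqref{integral}.

(2) Lemmas \ref{variation} and \ref{pants} give
$$-\partial_sg=a_1tf_1^-+O(t^3)=4a_1q_1^+t^2+O(t^3).$$
If $F$ is not a once-punctured torus, choose $q$ with $q_1^+\ne0$. Then \eqref{integral} gives $a_1=0$.

If $F$ is a once-punctured torus, choose any $q\neq0$. Then $a_1=q_1^+=0$ and $q_2^+\ne0$. So $\partial_sg=O(t^3)$, and hence $f_0=O(t^3)$. Also $f_1^+=O(t)$. Lemma \ref{pants} now gives $f_2^-=132\,q_2^+t^2+O(t^3)$ and $f_3^-=O(t^2)$. The terms with $j\ge4$ in Lemma \ref{variation} contribute $O(t^5)$, since $f_j^-$ vanishes at $t=0$. Therefore
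$$-\partial_sg=132\,a_2q_2^+t^4+O(t^5).$$
By \eqref{integral}, $a_2=0$. So $\varphi_2^+=8a_2=0$.

(3) Let $q$ be non-zero on the torus and zero on the other component of $\Sigma$. Then $a_1=q_1^+=0$ and $q_2^+\ne0$. Moreover $f_1^+$ and all the $f_j^-$ vanish at $t=0$. By Lemma \ref{variation}, $\partial_sg=O(t^2)$, so $f_0=O(t^2)$.

A non-zero translation field on the torus has the form $\big(\sum_{j\ge-1}c_ju_s^j\big)u_s\partial_{u_s}$, where $c_{-1}\ne0$ does not depend on $s$. Its contraction with $dG$ is a holomorphic 1-form on the torus minus a disk. So Stokes' theorem gives
$$c_{-1}f_1^++c_0f_0+\sum_{j\ge1}c_jt^jf_j^-=0.$$
Hence $f_1^+=O(t^2)$. By Lemma \ref{variation} and \eqref{ajs},
$$-\partial_sg=(b_2-sb_1^2)\,q_2^+t^2+O(t^3).$$
Now \eqref{integral} gives $b_2=b_1^2/2$, and \eqref{schwarzian} gives $\varphi_2^-=8b_2-\frac52b_1^2=\frac32b_1^2$.
\end{proof}

\section{Proofs of main results}

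Given a pants decomposition $P$ and $\beta\in P$, let $F_\beta$ be the component of $S\setminus(P\setminus\beta)$ which contains $\beta$. It is a four-punctured sphere or a once-punctured torus. We regard $\T(F_\beta)$ as the stratum of $\That(S)$ with nodes $P\setminus\beta$. Theorem \ref{slices} rests on the following local statement.

\begin{proposition}\label{cusp}
If $(\rho_P)^S\ne(\rho'_P)^S$ in $AH(S)$, then $\rho_P$ is a limit of points of $\partial B$ at which $\Phi$ has no limit.
\end{proposition}

\begin{proof}
We first claim that $\rho_P$ and $\rho'_P$ are not conjugate on $\pi_1(F_\beta)$ for some $\beta\in P$. Suppose otherwise, and consider the action of $\pi_1(S)$ on the tree dual to $P$. The image of a vertex stabilizer is a non-elementary group, so it has trivial centralizer. Hence for each vertex there is a unique M\"obius map conjugating $\rho_P$ to $\rho'_P$ on its stabilizer. The stabilizers of adjacent vertices lie in a common conjugate of some $\pi_1(F_\beta)$, so these maps all coincide. We may assume that they are the identity. Then for each $\gamma\in\pi_1(S)$, the element $\rho_P(\gamma)^{-1}\rho'_P(\gamma)$ centralizes the image of a vertex stabilizer, and so is trivial. This contradicts the hypothesis.

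Fix such a $\beta$ and put $F=F_\beta$. As $Z\in\T(F)$ tends to $P$ in $\That(S)$, Proposition \ref{converge} gives $\rho_Z\to\rho_P$ and $\rho'_Z\to\rho'_P$. So for $Z$ near $P$, the representations $\rho_Z$ and $\rho'_Z$ are not conjugate on $\pi_1(F)$. Their projective structures therefore differ by a non-zero $\varphi\in\QQ(F)$.

Since $d\ge2$, some $\alpha\in P\setminus\beta$ lies in the boundary of $F$. Label its punctures so that $p^+$ lies on $F$. Then $p^-$ lies on $F$ or on a thrice-punctured sphere. Suppose that the drift at $(Z,\alpha)$ is constant.

If $p^-$ lies on $F$, then $F$ is a four-punctured sphere. Proposition \ref{jets}(1) with $q=\varphi$ gives $2\varphi_1^+\varphi_1^-=0$. This is impossible, since $\varphi$ has a pole at every puncture. If $p^-$ lies on a thrice-punctured sphere, we contradict Proposition \ref{jets}(2). Indeed, $\varphi_1^+\ne0$ if $F$ is a four-punctured sphere, and $\varphi_2^+\neq0$ if $F$ is a once-punctured torus.

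So the drift is not constant. By Proposition \ref{drift}, $\Phi$ has no limit at $\rho_Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For every $P$, the groups $\rho_P\in\partial B_X$ and $\rho'_P\in\partial B_{X'}$ have different bottom conformal boundaries. Apply Proposition \ref{cusp} and Theorem \ref{dense}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slices}]
The map $\rho\mapsto\rho^S$ is continuous on $\overline B$, and it is injective because $\rho^S$ determines $\nu(\rho)$. So it is a homeomorphism onto the closure of $\{Q(\sigma(Y),Y)\}$ in $AH(S)$. This proves the first assertion.

Now let $U\subset\mathcal X$ be a connected open set meeting $\partial B$, and suppose that $\Phi$ has a limit at every point of $U\cap\partial B$. We must show that $\sigma=\sigma'$. The map $\Phi$ extends continuously to $U\cap\overline B$, and $\Phi(\rho_\nu)=\rho'_\nu$ there by \eqref{diagonal}. By Proposition \ref{cusp}, $\Phi(\rho)^S=\rho^S$ at every maximal cusp in $U$. By Theorem \ref{dense}, the same holds on all of $U\cap\partial B$.

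For $\gamma\in\pi_1(S)$, define
$$\Delta(\rho)=\tr^2\rho(\gamma)-\tr^2\Phi(\rho)(\gamma)$$
on $U\cap B$, and put $\Delta=0$ on $U\setminus B$. Then $\Delta$ is continuous, and it is holomorphic off its zero set. By Rad\'o's theorem it is holomorphic on $U$.

The open set $U\setminus\overline B$ is not empty. To see this, take a curve which is pinched at a maximal cusp in $U$. Its squared trace is a non-constant holomorphic function on $U$ which takes the value $4$. So the curve is elliptic at some point of $U$, and that point is not in $\overline B$.

Hence $\Delta=0$ on $U$, and by analytic continuation the squared traces agree on all of $B$. Squared traces determine an irreducible representation up to conjugacy. So $(\rho_Y)^S=(\rho'_Y)^S$ for all $Y$, that is, $\sigma=\sigma'$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{mcg} and \ref{acyl}]
Re-marking $S$ by $\psi$ turns the family $Y\mapsto\rho_{\psi Y}$ into a slice with skinning map $\psi^{-1}\sigma\psi$. Up to a homeomorphism of closures, the action of $\psi$ on $B$ is the natural map to this slice. By Theorem \ref{slices}, $\psi$ extends if and only if it commutes with $\sigma$. For $B_X$ this means that $\psi X=X$.

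For an acylindrical manifold, $\sigma$ is not constant, by Dumas--Kent \cite{DK}. So the compactification is not a Bers compactification. The image of $\sigma$ is bounded, by Thurston's Bounded Image Theorem (see \cite{kent}). A mapping class which commutes with $\sigma$ preserves this image. By proper discontinuity there are only finitely many such classes.
\end{proof}

To prove Theorem \ref{rigid} we fix the boundary point and vary the second slice.

\begin{proposition}\label{generic}
Suppose that $\nu$ has a conformal component $F$ which is not a thrice-punctured sphere, and that $\alpha\in p_\nu$ lies in its boundary. Fix $X$. Then there is a holomorphic function $H$ on $\T(\bar S)$ such that
\begin{enumerate}
\item $H(X')=0$ whenever the drift from $B_X$ to $B_{X'}$ at $(\nu,\alpha)$ is constant, and
\item $H(\psi X)\ne0$ for some $\psi\in\Mod(S)$.
\end{enumerate}
\end{proposition}

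\begin{proof}
Let $\rho^{X'}\in\partial B_{X'}$ be the point with end invariant $\nu$. Let $\varphi(X')\in\QQ(\Sigma)$ be the difference between the projective structures of $\rho^{X'}$ and $\rho^X$. The group $\rho^{X'}$ is a quasiconformal deformation of $\rho^X$ supported on the bottom component, so $\varphi(X')$ is holomorphic in $X'$.

We define a non-zero polynomial $h$ on $\QQ(\Sigma)$, using the description of $\QQ$ in Section \ref{projective}. After exchanging $p^+$ and $p^-$ if necessary, one of three cases occurs.
\begin{itemize}
\item $p^-$ lies on a thrice-punctured sphere. Let $h(\varphi)=\varphi_2^+$ if $F$ is a once-punctured torus, and $h(\varphi)=\varphi_1^+$ otherwise.
\item $p^+$ lies on a once-punctured torus, and $p^-$ does not lie on a thrice-punctured sphere. Let $h(\varphi)=\varphi_2^--\frac32(\varphi_1^-)^2$. Its linear part is non-zero if $p^-$ lies on a once-punctured torus, and its quadratic part is non-zero otherwise.
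\item Neither puncture lies on a thrice-punctured sphere or a once-punctured torus. Choose $q$ with $q_1^+q_1^-\neq0$, and let $h(\varphi)=\varphi_1^+q_1^-+\varphi_1^-q_1^+$. Then $h(q)\ne0$.
\end{itemize}
Put $H(X')=h(\varphi(X'))$. Property (1) is Proposition \ref{jets}.

Let $\{F_i\}$ be the one or two components of $\Sigma$ which are not thrice-punctured spheres. We view $\QQ(F_i)$ as a space of projective structures on $F_i$, with the structure coming from $\rho^X$ as origin. It contains the Bers slice $\mathcal B_i$ based at $F_i$ as a bounded domain. By the maximum principle in each factor, $h$ does not vanish identically on $\prod\partial\mathcal B_i$. By Theorem \ref{dense}, there is a point $c=(c_i)$ with $h(c)\ne0$ such that each $c_i$ is a maximal cusp. Let $P_i$ be the pants decomposition of $F_i$ pinched at $c_i$.

Let $\theta$ be the product of the positive Dehn twists about all the curves of the $P_i$, and let $X_n=\theta^nX$. We claim that $\varphi(X_n)\to c$, which proves (2).

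Choose a simple closed curve $\gamma_i$ in $F_i$ which crosses every curve of $P_i$. Bers' inequality \cite{bers-slice} gives
$$\ell_{\rho^{X_n}}(\theta^n\gamma_i)\le2\ell_{X_n}(\theta^n\gamma_i)=2\ell_X(\gamma_i).$$
On the other hand, $\frac1n\theta^n\gamma_i$ converges to a measured lamination with support $P_i$. The projective structures on $F_i$ with injective developing map form a compact set, and their holonomies lie in $AH(F_i)$. Let $\eta$ be the holonomy of an accumulation point of $\varphi(X_n)|_{F_i}$. Brock \cite{brock-length} proved that the length of weighted multicurves extends to a continuous function on $AH(F_i)\times\mathcal{ML}(F_i)$. So every curve of $P_i$ is parabolic in $\eta$. The only projective structure on $F_i$ with injective developing map and with $P_i$ parabolic is $c_i$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
That (1) implies (2) is Bers' argument, which we recall. Suppose that $Q(X,Y_n)\to\rho$ and that a subsequence of $Q(X',Y_n)$ converges to $\rho'$. The two sequences are uniformly quasiconformally conjugate, so $\rho$ and $\rho'$ are quasiconformally conjugate. They therefore have the same parabolics and ending laminations. If $\rho$ is rigid, these data determine $\nu(\rho')$, and hence $\rho'$.

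As in the proof of Corollary \ref{mcg}, a mapping class $\psi$ has a limit at $\rho$ if and only if $\Phi_{X,\psi^{-1}X}$ does. So (2) implies (3).

If $\rho=\rho_\nu\in\partial B_X$ is not rigid, then Proposition \ref{generic} applies to $\nu$. By Proposition \ref{drift}, $\Phi_{X,X'}$ has no limit at $\rho$ unless $H(X')=0$. Since $H(\psi X)\neq0$ for some $\psi$, condition (3) fails and the zero set of $H$ is a proper analytic subset.
\end{proof}

\begin{proof}[Proof of Corollary \ref{quotient}]
Let $\pi:\overline B_X\to K$ extend the identity, and put $\kappa(\nu)=\pi(\rho_\nu)$. If $X'=\psi X$, then conjugating $\pi$ by $\psi$ gives a continuous extension $\pi':\overline B_{X'}\to K$ of the identity. Since $K$ is Hausdorff, $\pi(\rho)=\pi'(\rho')$ for all $(\rho,\rho')\in\GG$. By \eqref{diagonal} and Proposition \ref{drift},
$$\kappa(\nu(\zeta(t)))=\pi'(\rho'_{\nu(\zeta(t))})=\kappa(\nu)$$
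for the drift from $B_X$ to $B_{X'}$.

Let $\nu$ lie in a stratum $\T(F_\beta)$. By Proposition \ref{generic} we may choose $\psi$ so that the drift is not constant. The stratum has complex dimension one, so the drift covers a neighborhood of $\nu$. Thus $\kappa$ is locally constant, and hence constant, on $\T(F_\beta)$. By Proposition \ref{converge}, it takes the same value at every pants decomposition containing $P\setminus\beta$.

Any two pants decompositions are joined by a sequence of moves, each of which changes one curve \cite{HT}. So $\pi$ is constant on the maximal cusps, and by Theorem \ref{dense} it is constant on $\partial B_X$. Since $\pi$ is onto, $K\setminus\T(S)$ is a single point.
\end{proof}

\end{document}
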